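\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\F{{\mathbb F}}\def\P{{\mathbb P}}
\def\SL{{\rm SL}}\def\GL{{\rm GL}}\def\PGL{{\rm PGL}}
\def\Sel{{\rm Sel}}\def\End{{\rm End}}\def\Jac{{\rm Jac}}
\def\Disc{{\rm Disc}}\def\inv{{\rm inv}}\def\Tr{{\rm Tr}}\def\ord{{\rm ord}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{On the average rank of genus two Jacobians\\ having real multiplication by $\sqrt2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $F$ denote the set of $\Q$-isomorphism classes of genus two curves over $\Q$ whose Jacobians $J$ satisfy
\[
\End(J)=\End(J_{\overline\Q})=\Z[\sqrt2].
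\]
These Jacobians are absolutely simple abelian surfaces of $\GL_2$-type. We may list the curves in $F$ by means of binary cubic forms. Given an integral form $f=at^3+bt^2u+ctu^2+du^3$ with $a\,\Disc(f)\ne0$, let $\theta$ be the class of $t$ in $L=\Q[t]/(f(t,1))$, put $\omega=a\theta$ and $\nu=a\theta^2+b\theta$, and consider
\begin{equation}\label{eq:Cf}
C_f:\quad y^2=N_{L/\Q}\bigl(\omega x^2+(a-c-2\nu)x-(a+c+2\nu)\bigr).
\end{equation}
We will see in \S\ref{sec:curves} that every curve in $F$ is isomorphic to some $C_f$, and in \S\ref{sec:last} that $C_f$ belongs to $F$ for $100\%$ of forms $f$.

Our goal is to show that the Mordell--Weil ranks of these Jacobians are bounded on average. Define the {\em height} of $f$ to be $H(f)=\max\{|a|,|b|,|c|,|d|\}$, and the {\em height} of $C\in F$ to be the least $H(f)$ with $C\cong C_f$. Our main result is the following.

\begin{theorem}\label{thm:selmer}
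When the curves in $F$ are ordered by height, the average size of the $\sqrt2$-Selmer groups of their Jacobians is bounded.
\end{theorem}

\noindent
Here an average is called bounded if its limsup is finite. A Jacobian of rank $r$ has at least $2^{r/2}$ elements in its $\sqrt2$-Selmer group, and so we deduce:

\begin{theorem}\label{thm:rank}
When the curves in $F$ are ordered by height, the average rank of their Jacobians is bounded. Moreover, those of rank at least $r$ have upper density $O(2^{-r/2})$.
\end{theorem}

Dimitrov, Gao, and Habegger \cite{DGH} proved that a genus two curve over $\Q$ whose Jacobian has rank $r$ has at most $c^{1+r}$ rational points, for an absolute constant $c$. Hence:

\begin{corollary}\label{cor:points}
There is an $\eta>0$ such that the curves in $F$ with more than $n$ rational points have upper density $O(n^{-\eta})$.
\end{corollary}

Average ranks were bounded for all elliptic curves by Bhargava and Shankar \cite{BS}, for Jacobians of odd hyperelliptic curves by Bhargava and Gross \cite{BG}, and for a family of $(1,2)$-polarized abelian surfaces by Laga \cite{Laga}. Members with extra endomorphisms have density zero in these families. For real multiplication, bounds are known for the quadratic twists of a fixed abelian variety admitting suitable $3$-isogenies, by work of Bhargava, Klagsbrun, Lemke Oliver, and Shnidman \cite{BKLS}, Shnidman \cite{Sh}, and Bruin, Flynn, and Shnidman \cite{BFS}. Koymans, Pagano, and Sofos \cite{KPS} and Koymans and Smith \cite{KS} have bounded Selmer moments in polynomial families in which the relevant Galois module stays fixed. In $F$ both the moduli and the Galois module $J[\sqrt2]$ vary. We know of no earlier bound for the family of all curves having a given real multiplication.

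We do not determine the value of the average in Theorem~\ref{thm:selmer}. The theorem also concerns the height defined above, and we make no claim for the orderings by conductor or by Faltings height.

Theorem~\ref{thm:selmer} is a case of a more general statement, which places no condition on the way in which the abelian varieties degenerate. Let $U$ be the space of binary cubic forms. For $\Disc(f)\neq0$, let $M_f$ be the group scheme of order four whose three nonzero points are permuted by Galois in the same way as the roots of $f$. These form a finite \'etale group scheme $M$ over $U^\circ=\{\Disc\ne0\}$.

\begin{theorem}\label{thm:general}
Let $P\in\Z[a,b,c,d]$ be a nonzero multiple of $a\,\Disc$, and let $J$ be an abelian scheme over $U_P=\{P\ne0\}\subset U_\Q$. Suppose that $J$ has an endomorphism $\pi$ with kernel isomorphic to $M$. Then
\[
\sum_{\substack{f\in U(\Z),\ P(f)\ne0\\ H(f)\le X}}\#\Sel_\pi(J_f)=O(X^4).
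\]
\end{theorem}

\subsection*{Method of proof}

The curves in $F$ are isomorphic to their own Richelot duals. Bending \cite{Be} used this, with the involution $x\mapsto2/x$, to give a generic three-parameter family of curves with real multiplication by $\sqrt2$. Equation \eqref{eq:Cf} is a reparametrization of his construction. Its advantage is that the cubic form governing $J[\sqrt2]$ is itself the free parameter. Elements of $H^1(\Q,J[\sqrt2])$ then correspond to $\SL_3(\Q)$-orbits of pairs of ternary quadratic forms with invariant $f$, as in \cite{WY,hcl3}, and integral orbits can be counted by the averaging method of \cite{dodqf,BS}.

The difficulty is that Selmer elements need not correspond to integral orbits. The variety $J_f$ has bad reduction at primes dividing $P(f)$ which the module $M_f$ does not detect, and Selmer elements may ramify there. There are typically of order $\log\log X$ such primes, so losing a constant factor at each would give an unbounded average. We therefore allow denominators at the small primes dividing $P(f)$ and impose the exact Selmer conditions there. Because $\pi$ is an endomorphism, each such prime contributes a local factor of at most one, whatever the reduction type. We lose constant factors only at the remaining primes. The two losses are balanced by a method of Erd\H os \cite{Er}, in the form given by Shiu \cite{Shiu} and Nair and Tenenbaum \cite{NT}. That method was brought into arithmetic statistics in \cite{CKPS,KPS}.

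\section{Outline of proof}

The argument has the following steps.
\begin{enumerate}[(1)]
\item We show that the Jacobians of the curves \eqref{eq:Cf} satisfy the hypotheses of Theorem~\ref{thm:general}, and that every curve in $F$ has this form.
\item We parametrize $H^1(K,M_f)$ by orbits of $G=\SL_3$ on the space $V$ of pairs of ternary quadratic forms.
\item When $\ord_pP(f)=k$, we construct a weight on $V(\Q_p)$ that counts each soluble orbit once. Its denominators and its period are both $p^{O(k)}$, uniformly in $p$.
\item We bound weighted counts of irreducible $G(\Z)$-orbits, with polynomial dependence on the period.
\item We apply an upper bound sieve, which counts Selmer elements when the small prime factors of $P(f)$ are prescribed.
\item We sum over these factors to obtain Theorem~\ref{thm:general}.
\item We show that $F$ contains $\gg X^4$ curves of height at most $X$, and deduce Theorem~\ref{thm:selmer}.
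\end{enumerate}
Step ($j$) is carried out in Section $j+2$.

In \S\S\ref{sec:orbits}--\ref{sec:proof} we fix $(P,J,\pi)$ as in Theorem~\ref{thm:general}, and implied constants may depend on it. We also fix an even integer $N$, divisible by enough primes that the finitely many schemes, morphisms, and polynomial identities used below extend over $\Z[1/N]$. In particular, $J_f$ has good reduction at all $p\nmid NP(f)$, and Selmer elements are unramified at such $p$.

\section{Parametrization of the curves}\label{sec:curves}

Let $K$ be a field of characteristic zero. We regard a polynomial $q=\alpha x^2+\beta x+\gamma$ as a binary quadratic form, and use the discriminant pairing
\[
\langle q_1,q_2\rangle=\beta_1\beta_2-2\alpha_1\gamma_2-2\gamma_1\alpha_2 .
\]
The group $\GL_2$ acts on these forms by similitudes.

We recall Richelot's construction; see \cite[Ch.~9]{CF}, and \cite[\S4]{BD} for the field of definition. Let $C:y^2=q_1q_2q_3$ be a genus two curve over $K$, where Galois permutes the $q_i$. Let $\Delta$ be the determinant with rows $(\gamma_i,\beta_i,\alpha_i)$, and put $h_1=q_2'q_3-q_2q_3'$, with $h_2,h_3$ defined cyclically. Then
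\begin{equation}\label{eq:dual}
\langle q_i,h_j\rangle=2\Delta\,\delta_{ij}.
\end{equation}
The two roots of $q_i$ determine a $2$-torsion point $[q_i]$. These points generate a maximal isotropic subgroup of $\Jac(C)[2]$, and every Galois-stable maximal isotropic subgroup arises in this way. If $\Delta=0$, the quotient by this subgroup is geometrically a product of elliptic curves. If $\Delta\ne0$, it is the Jacobian of $\widehat C:\Delta w^2=h_1(z)h_2(z)h_3(z)$. The quotient map $\rho$ is defined over $K$, satisfies $\rho^\dagger\rho=2$, and is induced by the correspondence
\begin{equation}\label{eq:corr}
q_1(x)h_1(z)+q_2(x)h_2(z)=0,\qquad yw=q_1(x)h_1(z)(x-z).
\end{equation}

For $n\in K^\times$, put $(\sigma_nq)(x)=x^2q(n/x)$ and
\[
B_n(q_1,q_2)=\langle q_1,\sigma_nq_2\rangle=n\beta_1\beta_2-2n^2\alpha_1\alpha_2-2\gamma_1\gamma_2 .
\]
This is a symmetric form of determinant $4n^3$.

\begin{lemma}\label{lem:frame}
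Suppose that $\Delta\ne0$ and that the $q_i$ are pairwise orthogonal for $B_n$. Then $z\mapsto n/z$ lifts to a $K$-isomorphism $\widehat C\to C$ if and only if $2n$ is a square in $K$. If $n=2$, then $\Jac(C)$ has an endomorphism $\pi$ over $K$ with $\pi^2=2$ and kernel $\{0,[q_1],[q_2],[q_3]\}$.
\end{lemma}

\begin{proof}
Put $b_i=B_n(q_i,q_i)$, so that $b_1b_2b_3=4n^3\Delta^2$. By \eqref{eq:dual} we have $h_i=2\Delta\,\sigma_nq_i/b_i$. Thus $\widehat C$ is the curve
\[
w^2=2n^{-3}z^6(q_1q_2q_3)(n/z),
\]
which proves the first assertion. For $n=2$, let $\pi$ be the composite of $\rho$ with the isomorphism given by $x'=2/z$, $y'=2w/z^3$. In these coordinates \eqref{eq:corr} becomes
\[
\frac{q_1(x)q_1(x')}{b_1}+\frac{q_2(x)q_2(x')}{b_2}=0,\qquad
yy'=\frac{2\Delta}{b_1}\,q_1(x)q_1(x')(xx'-2).
\]
This correspondence is symmetric. Hence $\pi^\dagger=\pi$, and $\pi^2=\pi^\dagger\pi=2$.
\end{proof}

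Orthogonal bases for $B_2$ are easy to write down. Scale the $q_i$ so that $\beta_i-\gamma_i=2$, when this is possible, and write
\begin{equation}\label{eq:qi}
q_i=\theta_ix^2+(\varphi_i+1)x+(\varphi_i-1).
\end{equation}
Then $B_2(q_i,q_j)=4(\varphi_i+\varphi_j-2\theta_i\theta_j)$. So the $q_i$ are pairwise orthogonal exactly when
\begin{equation}\label{eq:phi}
\varphi_i=\theta_i\theta_j+\theta_i\theta_k-\theta_j\theta_k\qquad(\{i,j,k\}=\{1,2,3\}).
\end{equation}
If the $\theta_i$ are the roots of $at^3+bt^2+ct+d$, then \eqref{eq:phi} reads $a\varphi_i=-2a\theta_i^2-2b\theta_i-c$. In that case $\Delta^2=16\prod_{i<j}(\theta_i-\theta_j)^2$, and the right side of \eqref{eq:Cf} is $(aq_1)(aq_2)(aq_3)$. Its coefficients are integral cubic forms in $a,b,c,d$.

\begin{proposition}\label{prop:family}
Let $P$ be the product of $a\,\Disc(f)$ and the discriminant of the binary sextic in \eqref{eq:Cf}. Then $P\neq0$, and the Jacobian of $C_f$ over $U_P$ satisfies the hypotheses of Theorem~$\ref{thm:general}$, with $\pi^2=2$.
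\end{proposition}

\begin{proof}
The form $t^3-tu^2$ gives the smooth curve $y^2=-2x(x^4-4)$, so $P\ne0$. Lemma~\ref{lem:frame} gives $\pi$ on the generic fiber, and it extends over $U_P$ because $U_P$ is normal. The nonzero points of its kernel are indexed by the roots of $f$.
\end{proof}

The converse is essentially due to Bending \cite{Be}. We prove it in the form that we need.

\begin{proposition}\label{prop:all}
Let $C$ be a genus two curve over $K$ whose Jacobian $J$ satisfies $\End(J)=\End(J_{\overline K})=\Z[\sqrt2]$. Then $C\cong C_f$ for some $f\in U(K)$ with $P(f)\ne0$. If $K=\Q$, we may take $f$ to be integral.
\end{proposition}

\begin{proof}
Let $\pi=\sqrt2$. The Rosati involution fixes $\pi$, and the only nontrivial automorphism of $C_{\overline K}$ is the hyperelliptic involution. The subgroup $J[\pi]=\pi J[2]$ is maximal isotropic, so it comes from a factorization $y^2=q_1q_2q_3$. As $J$ is geometrically simple, $\Delta\ne0$. Since $\pi^\dagger\pi=2$, Torelli's theorem gives a $K$-isomorphism $\iota:\widehat C\to C$ with $\pi=\iota_*\rho$. It covers some $\sigma\in\PGL_2(K)$.

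We claim that $\sigma q_i$ is proportional to $h_i$ for each $i$. Let $e\in J[2]$ be the difference of a root of $q_1$ and a root of $q_2$. By \eqref{eq:corr} we have $\rho(e)=[h_3]$. The form $(e_1,e_2)\mapsto\langle\pi e_1,e_2\rangle_{\rm Weil}$ on the $2$-adic Tate module is skew-symmetric, hence alternating. So $\pi e$ is a nonzero element of $J[\pi]$ that pairs trivially with $e$. The only such element is $[q_3]$. Thus $\iota_*[h_3]=[q_3]$, and the claim follows by symmetry.

By \eqref{eq:dual}, the claim says that $\langle q_j,\sigma q_i\rangle=0$ for $i\ne j$. The element $\sigma^{-1}$ has the same property. At most one element of $\PGL_2$ can have it, since no nontrivial element preserves the branch locus of $C$. Hence $\sigma^2=1$, and $\sigma$ transforms by conjugation when we change the coordinate $x$. Also $\sigma\ne1$, for otherwise the involution fixing the roots of $q_1$ would preserve each $q_i$ up to a scalar. We may therefore choose $x$ so that $\sigma$ is $x\mapsto n/x$. By Lemma~\ref{lem:frame}, $2n$ is a square, and after scaling $x$ we have $n=2$.

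The torus of maps $x\mapsto(rx+2s)/(sx+r)$ commutes with $\sigma$. Its eigenvectors in the dual of the space of quadratic forms are the functionals $q(\sqrt2)$, $q(-\sqrt2)$, and $2\alpha-\gamma$, which have distinct weights. The functional $\beta-\gamma$ has nonzero component along all three, so its translates span the dual space. The $K$-points of the torus are Zariski dense, so a further change of coordinate makes every $\beta_i-\gamma_i$ nonzero.

Now rescale the $q_i$ to have the shape \eqref{eq:qi}. They satisfy \eqref{eq:phi}, and the $\theta_i$ are distinct and permuted by Galois. The curve becomes $y^2=\lambda q_1q_2q_3$ with $\lambda\in K^\times$. It is isomorphic to $C_f$ for $f=a\prod(t-\theta_iu)$, where $a$ is any element of $\lambda K^{\times2}$. When $K=\Q$ we choose $a$ to clear denominators.
\end{proof}

\section{Parametrization of Selmer elements}\label{sec:orbits}

The facts in this section are standard (cf.\ \cite{WY,hcl3,BS}); we include short proofs.

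Let $V$ be the space of pairs $v=(A,B)$ of ternary quadratic forms, with coefficients $a_{ij},b_{ij}$ $(i\le j)$. The group $G=\SL_3$ acts on Gram matrices by $A\mapsto gAg^{T}$, and preserves
\[
\inv(v)=4\det(tA+uB)\in U .
\]
The map $\inv$ has a section over $\Z$, namely
\[
\kappa(f)=(x_1x_2-cx_2^2-ax_3^2,\ \ x_1x_3-dx_2^2-bx_3^2).
\]
Let $V^\circ=\inv^{-1}(U^\circ)$. We write $P(v)$ for $P(\inv(v))$.

\begin{proposition}\label{prop:orbits}
The stabilizer of $\kappa(f)$ is $M_f$, and $(g,f)\mapsto g\kappa(f)$ identifies $V^\circ$ with $(G\times U^\circ)/M$. Consequently, for $K\supset\Q$ and $f\in U^\circ(K)$, the $G(K)$-orbits with invariant $f$ are in bijection with $H^1(K,M_f)$. An orbit corresponds to zero if and only if its two conics have a common $K$-point.
\end{proposition}

\begin{proof}
After a linear change of $(t,u)$ we may suppose that $a\neq0$. Over $\overline K$ the self-adjoint operator $-A^{-1}B$ has distinct eigenvalues $\theta_i$. In an eigenbasis of determinant one we have
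\[
tA+uB=\sum c_i(t-\theta_iu)x_i^2,\qquad 4c_1c_2c_3=a.
\]
Any two such pairs differ by a diagonal matrix of determinant one. The stabilizer consists of the diagonal sign matrices of determinant one, so it is $M_f$. The map $(G\times U^\circ)/M\to V^\circ$ is thus a bijective morphism of smooth varieties in characteristic zero, hence an isomorphism. The bijection on orbits follows from $H^1(K,G)=1$. Finally, $M_f$ permutes the four common zeros of $A$ and $B$ simply transitively, and $(1:0:0)$ is a common zero for $\kappa(f)$. So the common zeros form the torsor attached to the orbit.
\end{proof}

By our convention on $N$, the isomorphism in Proposition~\ref{prop:orbits} holds over $\Z[1/N]$. As $G$-torsors over $\Z_p$ and $\F_p$ are trivial, we have:

\begin{lemma}\label{lem:good}
Let $f\in U(\Z_p)$ have nonzero discriminant. The orbit of the zero class meets $V(\Z_p)$. If $p\nmid N\Disc(f)$, then so does the orbit of every unramified class, and the reduction of $f$ has exactly $\#G(\F_p)$ preimages in $V(\F_p)$.
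\end{lemma}

Normalize Haar measures so that $G(\Z_p)$, $U(\Z_p)$, and $V(\Z_p)$ have volume one. For a function $\phi\geq0$ on $V(\Q_p)$, let
\[
O_\xi(\phi)=\int_{G(\Q_p)}\phi(gv)\,dg,
\]
where $v$ is any element of the orbit attached to $\xi\in H^1(\Q_p,M_f)$.

\begin{lemma}\label{lem:measure}
For $p\nmid N$ and measurable $\phi\ge0$, we have
\[
\int_{V(\Q_p)}\phi(v)\,dv=\frac{\#G(\F_p)}{p^8}\int_{U^\circ(\Q_p)}\frac1{\#M_f(\Q_p)}\sum_{\xi\in H^1(\Q_p,M_f)}O_\xi(\phi)\,df .
\]
\end{lemma}

\begin{proof}
The pullback of the form $dv$ to $G\times U^\circ$ is $G$-invariant and nowhere zero. It is therefore a unit $j(f)$ on $U^\circ$ times the product of $df$ and an invariant top form on $G$. Scaling $v$ by $\lambda$ commutes with $G$ and multiplies both $dv$ and $df$ by $\lambda^{12}$, so $j$ is homogeneous of degree zero. As $\Disc$ is irreducible, $j$ is a constant, which is a unit in $\Z[1/N]$. The formula follows by integrating along the fibers of $\inv$.
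\end{proof}

For $P(f)\ne0$, a class in $H^1(\Q_p,M_f)$ is {\em soluble} if it lies in the image of $J_f(\Q_p)/\pi J_f(\Q_p)$. We use the same word for the elements of its orbit. The following is where we use that $\pi$ is an endomorphism and not merely an isogeny.

\begin{lemma}\label{lem:mass}
For odd $p$, the number of soluble classes is $\#M_f(\Q_p)$, and so is at most $4$.
\end{lemma}

\begin{proof}
The kernel of reduction on the N\'eron model is a $\pi$-stable pro-$p$ subgroup of finite index in $J_f(\Q_p)$. Since $\pi$ divides $2$, it acts invertibly on this subgroup. By the snake lemma, the kernel and cokernel of $\pi$ on $J_f(\Q_p)$ have the same order.
\end{proof}

\section{Representatives with bounded denominators, and local weights}

Throughout this section, $p\nmid N$ and $k\ge1$. The constants in $O(k)$ are independent of $p$ and $k$. Let $\mu(p^k)$ be the measure of the set of $f\in U(\Z_p)$ with $\ord_pP(f)=k$. For such $f$, both $a$ and $\Disc(f)$ have valuation at most $k$.

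\begin{lemma}\label{lem:denom}
There is an integer $c_1\geq1$ such that, for every $f\in U(\Z_p)$ with $\ord_pP(f)=k$, every $G(\Q_p)$-orbit with invariant $f$ meets the lattice $\Lambda=p^{-c_1k}V(\Z_p)$.
\end{lemma}

\begin{proof}
The operator $-A^{-1}B$ makes $\Q_p^3$ a free module of rank one over $L=\Q_p[\theta]$. On this module $tA+uB=\Tr(\delta(t-\theta u)x^2)$ for some $\delta\in L^\times$. Changing the generator multiplies $\delta$ by a square, so we may assume that $\delta$ and $p/\delta$ are integral. In the basis $1,\theta,\theta^2$, the coefficients of the pair then have valuation at least $-O(k)$. Its invariant in this basis is $\lambda f$, where $\lambda=4N_{L/\Q_p}(\delta)\Disc(f)/a^5$ has valuation $O(k)$. The determinant of our change of basis is a square root of $\lambda$. Dividing one basis vector by this determinant gives the required element of the original $G(\Q_p)$-orbit.
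\end{proof}

Let $\Omega$ be the set of $v\in\Lambda$ with $\inv(v)\in U(\Z_p)$ and $\ord_pP(v)=k$. For $v\in\Omega$, let $m(v)\geq1$ be the measure of $\{g\in G(\Q_p):gv\in\Lambda\}$. Following the weighting used in \cite{BS}, we define
\[
\phi_{p,k}(v)=\begin{cases}1/m(v)&\text{if $v\in\Omega$ is soluble,}\\0&\text{otherwise.}\end{cases}
\]

\begin{proposition}\label{prop:weights}
The function $\phi_{p,k}:V(\Q_p)\to[0,1]$ is $G(\Z_p)$-invariant, and has the following properties.
\begin{enumerate}[\rm(a)]
\item It is invariant under translation by $p^{c_2k}V(\Z_p)$, for an integer $c_2$ independent of $p$ and $k$.
\item If $f\in U(\Z_p)$ has $\ord_pP(f)=k$, then $O_\xi(\phi_{p,k})=1$ for every soluble $\xi\in H^1(\Q_p,M_f)$.
\item We have $\int\phi_{p,k}(v)\,dv\le\mu(p^k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $R=\Z[1/N][V][1/P]$. Take $v\in\Omega$ and $v'\equiv v\pmod{p^{c_2k}}$. Any fixed $r\in R$ satisfies
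\begin{equation}\label{eq:fixed}
\ord_pr(v)\ge-O(k),\qquad \ord_p(r(v')-r(v))\ge c_2k-O(k),
\end{equation}
once $c_2$ is large. In particular $v'\in\Omega$.

We first compare $m(v)$ and $m(v')$. The map $G\times U^\circ\to V^\circ$ is finite, so the matrix entries on $G$ are integral over $R$. By \eqref{eq:fixed}, if $g_1\in G(\overline\Q_p)$ and $g_1\kappa(f)\in\Omega$, then the entries of $g_1$ and $g_1^{-1}$ have valuation at least $-O(k)$. Applying this to both $v$ and $gv$, we see that the same bound holds for any $g$ with $gv\in\Lambda$. This shows that $m(v)$ is finite. The bound holds equally if $gv'\in\Lambda$. For all such $g$ we have $g(v'-v)\in\Lambda$ when $c_2$ is large. Hence $m(v)=m(v')$.

It remains to show that $v'$ is soluble if $v$ is. Twist the pullback of $J$ by the $M$-torsor $G\times U^\circ\to V^\circ$. This gives a smooth scheme $Y$ over $R$, whose fiber $Y_v$ has a $\Q_p$-point exactly when $v$ is soluble. The scheme $Y$ is finite over the pullback of $J$, and an abelian scheme over a normal base is projective. So we may fix an embedding $Y\subset\P^n_R$, of codimension $s$ say.

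A point of $Y_v(\Q_p)$ has coordinates $y\in\Z_p^n$ in one of the standard affine charts. Let $I$ be the ideal of $Y$ in this chart. By smoothness, there are finitely many systems $e_j=(e_{j1},\dots,e_{js})$ of elements of $I$, with $s\times s$ Jacobian minors $D_j$ and polynomials $r_j$, such that $r_jI\subset(e_j)$ and the products $r_jD_j$ generate the unit ideal modulo $I$. By \eqref{eq:fixed}, there is a $j$ for which both $r_j(v,y)$ and $D_j(v,y)$ have valuation $O(k)$. Moreover $e_j(v',y)$ has valuation at least $c_2k-O(k)$. For large $c_2$, Hensel's lemma gives $y'$ with
\[
e_j(v',y')=0,\qquad \ord_p(y'-y)\ge c_2k-O(k).
\]
Then $r_j(v',y')\ne0$, so all of $I$ vanishes at $(v',y')$. Thus $v'$ is soluble.

(b) The function $m$ is constant on the intersection of an orbit with $\Lambda$, and this intersection is nonempty by Lemma~\ref{lem:denom}.

(c) By (b) and Lemmas~\ref{lem:measure} and~\ref{lem:mass}, the integral equals $p^{-8}\,\#G(\F_p)\,\mu(p^k)$.
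\end{proof}

\section{Counting irreducible elements of bounded height}

We call $v\in V(\Q)$ {\em irreducible} if $f=\inv(v)$ is irreducible over $\Q$ and the class of $v$ in $H^1(\Q,M_f)$ is nonzero. Such an element has trivial stabilizer in $G(\Q)$. By Proposition~\ref{prop:orbits}, it cannot have $a_{11}=b_{11}=0$.

We say that a function $\psi:V(\Q)\to\R$ has {\em level} $r$ if it is supported on $r^{-1}V(\Z)$ and is invariant under translation by $rV(\Z)$. We then put
\[
\textstyle\int\psi=r^{-12}\displaystyle\sum_{v\in r^{-1}V(\Z)/rV(\Z)}\psi(v).
\]
This is the integral of $\psi$ over the finite adeles. For a $G(\Z)$-invariant function $\phi\ge0$, let $\mathcal N(\phi;X)$ be the sum of $\phi$ over the irreducible $G(\Z)$-orbits whose invariant has height at most $X$.

\begin{proposition}\label{prop:count}
Suppose that $\phi=\sum_{i=1}^\ell\psi_i$ is nonnegative and $G(\Z)$-invariant, where each $\psi_i$ has level at most $r$ and $|\psi_i|\le1$. Then
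\[
\mathcal N(\phi;X)\ll X^4\textstyle\int\phi+\ell r^{35}X^{11/3}.
\]
\end{proposition}

\begin{proof}
Put $T=X^{1/3}$. Over $\R$, a pair with invariant $f$ may be written as $\Tr(l\cdot x^2)$ on $\R^3$ or $\R\times\C$, where the components of $l$ are linear factors of $f$. The product of the norms of the three factors is $\asymp H(f)$, and a diagonal matrix of determinant one makes these norms equal. So each $G(\R)$-orbit in $V^\circ(\R)$ with $H(f)\le X$ contains a vector of norm $O(T)$. Therefore there is a fixed ball $\mathcal B\subset V(\R)$ such that, for $v$ in any such orbit, the set of $g\in G(\R)$ with $v\in gT\mathcal B$ has measure $\gg1$. Unfolding gives
\begin{equation}\label{eq:avg}
\mathcal N(\phi;X)\ll\int_{G(\Z)\backslash G(\R)}\ \sum_{\substack{v\in gT\mathcal B\\ v\ \rm irreducible}}\phi(v)\,dg .
\end{equation}

We enlarge the domain to a Siegel set. There $g$ is the product of ${\rm diag}(t_1,t_2,t_3)$ with an element of a fixed compact set, where $s_1=t_2/t_1$ and $s_2=t_3/t_2$ are at least $\sqrt3/2$. The measure in these variables is $(s_1s_2)^{-2}d^\times s_1\,d^\times s_2$. The region $gT\mathcal B$ lies in a box
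\[
|a_{ij}|,\,|b_{ij}|\le CTt_it_j ,
\]
whose volume is a constant times $T^{12}$ and whose sides are all $\gg Tt_1^2$.

If $CTt_1^2<1/r$, every point of the box in the support of $\phi$ has $a_{11}=b_{11}=0$. So this part of the cusp contributes nothing. Otherwise, since $\phi\ge0$, we may sum over all points of the box. Suppose that $\psi_i$ has level $r_i$. Its support lies in $r_i^{24}$ cosets of $r_iV(\Z)$. A box with sides $L_1,\dots,L_{12}$ contains $\prod(L_j/r_i+O(1))$ points of each coset. As $r_i/L_j\ll r^2$, we obtain
\[
\sum_{v\in\rm box}\psi_i(v)={\rm Vol(box)}\textstyle\int\psi_i+O(r^{35}T^{11}t_1^{-2}).
\]
We sum over $i$ and insert the result into \eqref{eq:avg}. The function $t_1^{-2}=s_1^{4/3}s_2^{2/3}$ is integrable on the Siegel set, and the proposition follows.
\end{proof}

\section{Sieving to Selmer elements}

For $p\nmid N$, let $\varrho(p)=\sum_{k\ge1}\mu(p^k)$ be the density of $f\in U(\Z_p)$ with $p\mid P(f)$. Let $\varrho'(p)$ be the corresponding density in $V(\Z_p)$. By Lemma~\ref{lem:good},
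\begin{equation}\label{eq:rho}
1-\varrho'(p)=p^{-8}\,\#G(\F_p)\,(1-\varrho(p))\le1-\varrho(p).
\end{equation}
We use the standard bounds for the number of zeros of a nonzero polynomial modulo prime powers. They give $\varrho(p),\varrho'(p)\ll1/p$. After enlarging $N$, they also give $\varrho(p),\varrho'(p)\le1/2$, and an $\alpha\in(0,1)$ such that for all $m$ prime to $N$,
\begin{equation}\label{eq:alpha}
\text{the condition $m\mid P$ has density at most $m^{-\alpha}$, both in $U(\Z)$ and in $V(\Z)$.}
\end{equation}
Extend $\mu$ multiplicatively to the integers prime to $N$.

Let $\mathcal U$ be the set of irreducible $f\in U(\Z)$ with $P(f)\ne0$ and $H(f)\le X$. For $f\in\mathcal U$, let $n(f)$ be the largest divisor of $P(f)$ prime to $N$. Given $m$ and $z$, let $\mathcal U(m,z)$ consist of those $f\in\mathcal U$ for which $n(f)=mm'$, with $m'$ prime to $m$ and free of prime factors less than $z$.

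Let $S_m(f)\subset\Sel_\pi(J_f)$ be the subgroup of classes that are locally trivial at every prime dividing $NP(f)$ but not $m$. The groups $H^1(\Q_p,M_f)$ have bounded order for $p\mid N$. So Lemma~\ref{lem:mass} gives, for $m\mid n(f)$,
\begin{equation}\label{eq:index}
\#\Sel_\pi(J_f)\ll4^{\omega(n(f)/m)}\,\#S_m(f),
\end{equation}
where $\omega$ now counts distinct prime factors.

\begin{proposition}\label{prop:sieve}
There is a $\delta\in(0,1/8)$ such that, for all $m,z\le X^\delta$ with $m$ prime to $N$,
\begin{align}
\sum_{f\in\mathcal U(m,z)}\#S_m(f)&\ll X^4\mu(m)\prod_{\substack{p<z\\ p\nmid mN}}(1-\varrho(p))+X^{15/4},\label{eq:A}\\
\sum_{f\in\mathcal U,\ m\mid P(f)}\#S_1(f)&\ll X^4m^{-\alpha}+X^{15/4}.\label{eq:B}
\end{align}
\end{proposition}

\begin{proof}
Put $\phi_p=\phi_{p,k}$ if $p^k\,\|\,m$ with $k\ge1$, and let $\phi_p$ be the indicator function of $V(\Z_p)$ if $p\nmid m$. Take $f\in\mathcal U(m,z)$ and a nonzero $\xi\in S_m(f)$, represented by $v\in V(\Q)$. By strong approximation for $\SL_3$,
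\[
\sum_{g\in G(\Z)\backslash G(\Q)}\ \prod_p\phi_p(gv)=\prod_pO_\xi(\phi_p).
\]
Each factor on the right is at least one. For $p\mid m$ this is Proposition~\ref{prop:weights}(b). For other $p$ it follows from Lemma~\ref{lem:good}, because either $\xi$ is trivial at $p$, or $p\nmid NP(f)$ and $\xi$ is unramified at $p$. Since $v$ has trivial stabilizer, the irreducible $G(\Z)$-orbits belonging to $\xi$ have total weight at least one.

Let $\lambda_e$ be Selberg's weights for the primes $p<z$ with $p\nmid mN$ and the densities $\varrho'(p)$. They are supported on squarefree $e<z$, and satisfy $\lambda_1=1$ and $|\lambda_e|\le1$. Since $\varrho'(p)\ll1/p$ and $\varrho'(p)\le1/2$, the mean of $(\sum_{e\mid P(v)}\lambda_e)^2$ is $\ll\prod(1-\varrho'(p))$, the product being over these primes \cite[Chs.~3--4]{HR}. Put
\[
\phi(v)=\Bigl(\sum_{e\mid P(v)}\lambda_e\Bigr)^2\prod_p\phi_p(v).
\]
The square equals one when $\inv(v)\in\mathcal U(m,z)$. So the nonzero classes contribute at most $\mathcal N(\phi;X)$ to \eqref{eq:A}.

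On expanding the square, $\phi$ becomes a sum of at most $z^2$ functions bounded by one. By Proposition~\ref{prop:weights}(a), each has level at most $m^{c_1+c_2}z^2$. By Proposition~\ref{prop:weights}(c) and \eqref{eq:rho},
\[
\textstyle\int\phi\ll\mu(m)\displaystyle\prod_{p<z,\ p\nmid mN}(1-\varrho(p)).
\]
Proposition~\ref{prop:count} now gives the desired bound for the nonzero classes, if $\delta$ is small enough. The zero classes contribute $\#\mathcal U(m,z)$. This obeys the same bound, by Selberg's sieve applied to the box $H(f)\le X$ in residue classes modulo $m^2$. This proves \eqref{eq:A}.

For \eqref{eq:B}, argue in the same way with $\phi$ the indicator function of $\{v\in V(\Z):m\mid P(v)\}$, and use \eqref{eq:alpha}.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}

As $P(f)\ll X^{\deg P}$, we always have $4^{\omega(n(f))}\ll_\varepsilon X^\varepsilon$.

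There are $O_\varepsilon(X^{3+\varepsilon})$ reducible forms of height at most $X$. For these, $M_f$ is an extension of $\Z/2\Z$ by $\Z/2\Z$, so only $O(4^{\omega(n(f))})$ classes are unramified outside $NP(f)$. Reducible forms therefore contribute $o(X^4)$.

Now let $f\in\mathcal U$, and put $Z=X^\delta$ and $z_0=Z^{\alpha/4}$. List the prime powers exactly dividing $n=n(f)$ in increasing order of the primes. Let $m$ be the longest initial product that is at most $Z$. If $m\ne n$, let $q^k$ be the next prime power. Then $mq^k>Z$, every prime dividing $m$ is less than $q$, and every prime dividing $n/m$ is at least $q$. We consider four cases.

\medskip\noindent
{\bf Case 1: $m=n$ or $q\ge z_0$.} Here $\omega(n/m)=O(1)$ and $f\in\mathcal U(m,z_0)$. By \eqref{eq:index} and \eqref{eq:A}, these forms contribute
\[
\ll X^4\sum_{m\le Z}\mu(m)\prod_{\substack{p<z_0\\p\nmid mN}}(1-\varrho(p))+ZX^{15/4}
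\ \le\ X^4\prod_{\substack{z_0\le p\le Z\\ p\nmid N}}(1+\varrho(p))+ZX^{15/4}\ \ll\ X^4 .
\]

\noindent
{\bf Case 2: $q<z_0$ and $m\le Z^{1/2}$.} Then $q^k>Z^{1/2}$. So $P(f)$ is divisible by the least power of $q$ exceeding $Z^{1/2}$, and this power is at most $Z$. There are fewer than $z_0$ choices for $q$. By \eqref{eq:index} with $m=1$, and by \eqref{eq:B}, the contribution is
\[
\ll_\varepsilon X^\varepsilon z_0\,(X^4Z^{-\alpha/2}+X^{15/4})=o(X^4).
\]

\noindent
{\bf Case 3: $q\le\log X$ and $m>Z^{1/2}$.} Only $X^{o(1)}$ integers $m\le Z$ have all their prime factors below $\log X$. As in Case 2, the contribution is $\ll_\varepsilon X^\varepsilon(X^4Z^{-\alpha/2}+X^{15/4})=o(X^4)$.

\medskip\noindent
{\bf Case 4: $\log X<q<z_0$ and $m>Z^{1/2}$.} Define $j\geq1$ by $Z^{1/(j+1)}\le q<Z^{1/j}$, and put $y=Z^{1/j}$. Then $f\in\mathcal U(m,Z^{1/(j+1)})$, and $\omega(n/m)\le c_3j$ for a constant $c_3$. Since $y>\log X$, we have $j\le\log Z/\log\log X$. So the error terms in \eqref{eq:A} contribute $O_\varepsilon(ZX^{15/4+\varepsilon})$ in total. The product of $1-\varrho(p)$ over $Z^{1/(j+1)}\le p<y$ is $\gg1$. The main terms therefore contribute
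\[
\ll X^4\sum_j4^{c_3j}\Sigma_j,\qquad\text{where}\qquad
\Sigma_j=\sum_{\substack{m>Z^{1/2}\\ p\mid m\,\Rightarrow\,p<y}}\mu(m)\prod_{\substack{p<y\\p\nmid mN}}(1-\varrho(p)).
\]

We bound $\Sigma_j$ by Rankin's trick. Let $c_4$ be a large constant and $\beta=c_4/\log y$. For large $X$ we have $\beta\le\alpha/2$. Inserting the factor $(m/Z^{1/2})^\beta$ gives
\[
\Sigma_j\le e^{-c_4j/2}\prod_{p<y,\ p\nmid N}\Bigl(1+\sum_{k\ge1}\mu(p^k)(p^{k\beta}-1)\Bigr).
\]
We have $p^{k\beta}-1\le k\beta\,p^{k\beta}\log p$. For $k\le4/\alpha$ we use $p^{k\beta}\le e^{4c_4/\alpha}$ and $\mu(p^k)\ll1/p$. For $k>4/\alpha$ we use $\mu(p^k)p^{k\beta}\le p^{-\alpha k/2}$, which follows from \eqref{eq:alpha}. The inner sum is thus $O_{c_4}(\beta\log p/p)$, and so the product is $O_{c_4}(1)$. Choosing $c_4$ with $e^{c_4/2}\ge2\cdot4^{c_3}$, we conclude that $\sum_j4^{c_3j}\Sigma_j=O(1)$.

\medskip
Each case contributes $O(X^4)$, and Theorem~\ref{thm:general} is proved. \qed

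\section{The number of curves of bounded height in $F$}\label{sec:last}

To pass from a sum over forms to an average over isomorphism classes of curves, we need a lower bound for the number of classes.

\begin{proposition}\label{prop:number}
When integral binary cubic forms are ordered by height, $100\%$ of them give curves $C_f$ in $F$. The number of curves in $F$ of height at most $X$ is $\asymp X^4$.
\end{proposition}

\begin{proof}
A very general point of the Humbert surface of discriminant $8$ is a complex Jacobian with endomorphism ring $\Z[\sqrt2]$ (see \cite[Ch.~IX]{vdG}). By Proposition~\ref{prop:all} with $K=\C$, it is a fiber of the family in Proposition~\ref{prop:family}. So the geometric generic fiber of that family has endomorphism ring $\Z[\sqrt2]$. By Masser's specialization theorem \cite{Ma}, the forms of height at most $X$ at which the geometric endomorphism ring is larger lie on a hypersurface of degree $(\log X)^{O(1)}$. There are thus $o(X^4)$ of them, which proves the first assertion.

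By Davenport and Heilbronn \cite{DH}, there are $\gg Y$ cubic fields of absolute discriminant at most $Y$. By the equidistribution of their shapes \cite{BH}, a positive proportion of them have shape in a fixed compact set. The rings of integers of these fields are given by reduced binary cubic forms of height $O(Y^{1/4})$. So the forms of height at most $X$ define $\gg X^4$ distinct cubic fields, and this remains true after we discard $o(X^4)$ forms. A curve $C_f\in F$ determines $\pm\sqrt2\in\End(J)$, hence the module $M_f$, and hence the cubic algebra of $f$. This gives the lower bound, and the upper bound is clear.
\end{proof}

By Proposition~\ref{prop:all}, every curve in $F$ has a well-defined height. By Proposition~\ref{prop:family} and Theorem~\ref{thm:general}, the sum of $\#\Sel_{\sqrt2}(J)$ over the curves in $F$ of height at most $X$ is $O(X^4)$. Dividing by the count in Proposition~\ref{prop:number} proves Theorem~\ref{thm:selmer}.

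If $J(\Q)$ has rank $r$ over $\Z$, then it has rank $r/2$ over $\Z[\sqrt2]$, and so
\[
2^{r/2}\le\#\bigl(J(\Q)/\sqrt2\,J(\Q)\bigr)\le\#\Sel_{\sqrt2}(J).
\]
Theorem~\ref{thm:rank} and Corollary~\ref{cor:points} now follow from Markov's inequality.

\begin{thebibliography}{99}

\bibitem{Be} P.~R. Bending, Curves of genus 2 with $\sqrt2$ multiplication, arXiv:math/9911273.

\bibitem{hcl3} M. Bhargava, Higher composition laws III: The parametrization of quartic rings, {\em Ann. of Math.} {\bf 159} (2004).

\bibitem{dodqf} M. Bhargava, The density of discriminants of quartic rings and fields, {\em Ann. of Math.} {\bf 162} (2005).

\bibitem{BG} M. Bhargava and B.~H. Gross, The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point, in {\em Automorphic representations and $L$-functions}, Tata Inst. Fund. Res., 2013.

\bibitem{BH} M. Bhargava and P. Harron, The equidistribution of lattice shapes of rings of integers in cubic, quartic, and quintic number fields, {\em Compos. Math.} {\bf 152} (2016).

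\bibitem{BKLS} M. Bhargava, Z. Klagsbrun, R.~J. Lemke Oliver, and A. Shnidman, 3-isogeny Selmer groups and ranks of abelian varieties in quadratic twist families over a number field, {\em Duke Math. J.} {\bf 168} (2019).

\bibitem{BS} M. Bhargava and A. Shankar, Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves, {\em Ann. of Math.} {\bf 181} (2015).

\bibitem{BD} N. Bruin and K. Doerksen, The arithmetic of genus two curves with $(4,4)$-split Jacobians, {\em Canad. J. Math.} {\bf 63} (2011).

\bibitem{BFS} N. Bruin, E.~V. Flynn, and A. Shnidman, Genus two curves with full $\sqrt3$-level structure and Tate--Shafarevich groups, arXiv:2102.04319.

\bibitem{CF} J.~W.~S. Cassels and E.~V. Flynn, {\em Prolegomena to a middlebrow arithmetic of curves of genus 2}, Cambridge Univ. Press, 1996.

\bibitem{CKPS} S. Chan, P. Koymans, C. Pagano, and E. Sofos, 6-torsion and integral points on quartic threefolds, preprint, 2024.

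\bibitem{DH} H. Davenport and H. Heilbronn, On the density of discriminants of cubic fields II, {\em Proc. Roy. Soc. London Ser. A} {\bf 322} (1971).

\bibitem{DGH} V. Dimitrov, Z. Gao, and P. Habegger, Uniformity in Mordell--Lang for curves, {\em Ann. of Math.} {\bf 194} (2021).

\bibitem{Er} P. Erd\H os, On the sum $\sum_{k=1}^x d(f(k))$, {\em J. London Math. Soc.} {\bf 27} (1952).

\bibitem{vdG} G. van der Geer, {\em Hilbert modular surfaces}, Springer, 1988.

\bibitem{HR} H. Halberstam and H.-E. Richert, {\em Sieve methods}, Academic Press, 1974.

\bibitem{KPS} P. Koymans, C. Pagano, and E. Sofos, Elliptic fibrations and $3\cdot2^k$, preprint, 2024.

\bibitem{KS} P. Koymans and A. Smith, Tamagawa ratios and unbounded Selmer moments, arXiv:2606.31649.

\bibitem{Laga} J. Laga, Arithmetic statistics of Prym surfaces, {\em Math. Ann.} {\bf 386} (2023).

\bibitem{Ma} D.~W. Masser, Specializations of endomorphism rings of abelian varieties, {\em Bull. Soc. Math. France} {\bf 124} (1996).

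\bibitem{NT} M. Nair and G. Tenenbaum, Short sums of certain arithmetic functions, {\em Acta Math.} {\bf 180} (1998).

\bibitem{Shiu} P. Shiu, A Brun--Titchmarsh theorem for multiplicative functions, {\em J. reine angew. Math.} {\bf 313} (1980).

\bibitem{Sh} A. Shnidman, Quadratic twists of abelian varieties with real multiplication, arXiv:1710.04086.

\bibitem{WY} D.~J. Wright and A. Yukie, Prehomogeneous vector spaces and field extensions, {\em Invent. Math.} {\bf 110} (1992).

\end{thebibliography}
\end{document}
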